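\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\newtheorem*{subspace}{Subspace Theorem}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ux}{\mathbf x}
\newcommand{\uy}{\mathbf y}
\newcommand{\uz}{\mathbf z}
\newcommand{\ub}{\mathbf b}
\newcommand{\uk}{\mathbf k}
\newcommand{\uL}{\mathbf L}
\newcommand{\uK}{\mathbf K}
\newcommand{\uX}{\mathbf X}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Decomposable form inequalities]{A Short Proof of a Uniform Asymptotic
Estimate for Decomposable Form Inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
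Let $F$ be an integral decomposable form of finite type, of degree $d$ in $n$
variables. We show that the number of integer solutions to $|F(\ux)|\le m$
differs from the volume of the set of real solutions by $O(m^{(n-1)/d})$,
uniformly in $F$. This contains Thunder's asymptotic estimate, and the proof is
much shorter. It uses only the quantitative subspace theorem and classical
tools.
\end{abstract}

\maketitle

\section*{Introduction}

A \emph{decomposable form} of degree $d$ in $n$ variables is a product
$F(\uX)=L_1(\uX)\cdots L_d(\uX)$ of nonzero linear forms with complex
coefficients. Suppose $F\in\Z[\uX]$ and $m\ge1$, and let $N_F(m)$ count the
$\ux\in\Z^n$ with
\begin{equation}\label{ineq}
|F(\ux)|\le m .
\end{equation}
The real solutions to \eqref{ineq} fill a region of volume $m^{n/d}V(F)$, where
$V(F)$ is the volume for $m=1$. The problem is to compare these two quantities.

One says that $F$ is of \emph{finite type} if, for every nonzero subspace
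$W\subseteq\R^n$ defined over $\Q$ (including $\R^n$), the set
$\{\ux\in W:|F(\ux)|\le1\}$ has finite volume in $W$. Taking $W$ to be a line
shows that
\begin{equation}\label{one}
|F(\ux)|\ge1\qquad\text{for all nonzero }\ux\in\Z^n .
\end{equation}

For irreducible binary forms with $d\ge3$, Mahler \cite{M} proved that
$N_F(m)=m^{2/d}V(F)+O_F(m^{1/(d-1)})$. Thunder \cite{T1} obtained an asymptotic
formula for every form of finite type. Its error term grows with the height
\[
\cH(F)=\prod_{i=1}^d\|\uL_i\|,
\]
where $\uL_i$ is the coefficient vector of $L_i$ and $\|\cdot\|$ is the
Euclidean norm. In \cite{T3} he found an error term which instead decreases with
\[
\fm(F)=\inf\{\cH(F\circ T):T\in\GL_n(\R),\ |\det T|=1\}.
\]
This required a condition on an invariant $a'(F)$, whose definition we recall in
Section~4. Later work has extended the theory to the $p$-adic setting \cite{L}
and to forms with rational zeros \cite{St}. The survey \cite{EGS} notes that
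error terms independent of $F$ were still lacking for binary forms of even
degree.

Our purpose is to give a simpler proof of the main theorem of \cite{T3}. It
turns out to be easier to prove a stronger statement, in which neither $\fm(F)$
nor $a'(F)$ appears.

\begin{theorem}\label{main}
Let $F\in\Z[\uX]$ be a decomposable form of finite type, of degree $d$ in
$n\ge2$ variables. For all $m\ge1$,
\[
|N_F(m)-m^{n/d}V(F)|\ll m^{(n-1)/d},
\]
with an implicit constant depending only on $n$ and $d$.
\end{theorem}

No smaller exponent works uniformly in $F$; see Section~5. Thunder's estimate
\cite[Theorem 2]{T3} follows by comparing exponents.

\begin{theorem}[Thunder]\label{thunder}
Let $F$ and $m$ be as in Theorem~\ref{main}, with $\fm(F)\le m^{1/n}$. Assume
$a'(F)<d/n$, as is always the case when $\gcd(n,d)=1$. Then
$1\le a'(F)\le\frac dn-\frac1{n(n-1)}$, and
\begin{align*}
|N_F(m)-m^{n/d}V(F)|&\ll
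\Bigl(\frac{m}{\fm(F)^{na'(F)/d}}\Bigr)^{\frac{n-1}{d-a'(F)}}(1+\log m)^{n-2},\\
|N_F(m)-m^{n/d}V(F)|&\ll
\Bigl(\frac{m}{\fm(F)^{1-\frac1{d(n-1)}}}\Bigr)^{\frac{n(n-1)^2}{d(n-1)^2+1}}
(1+\log m)^{n-2},
\end{align*}
with implicit constants depending only on $n$ and $d$.
\end{theorem}

Theorem~\ref{main} also settles the conjecture made in the introduction of
\cite{T3}.

\begin{corollary}
For $F$ and $m$ as in Theorem~\ref{main},
$N_F(m)\ll m^{n/d}V(F)+m^{(n-1)/d}$. In particular, $V(F)\ll m^{-1/d}$ implies
$N_F(m)\ll m^{(n-1)/d}$.
\end{corollary}

Inserting the volume bounds of \cite[Theorems 1 and 4]{T3} into the Corollary
recovers Theorems 3 and 5 of that paper. We neither use nor reprove those volume
bounds.

The proof in \cite{T3} compares points with volume in one large cube and covers
the rest of the region by convex sets. This leaves a number of exceptional
subspaces that grows like a power of $\log m$. Their total contribution is then
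estimated with the help of the principal theorems of \cite{T1} and \cite{T2}.

We instead cut the whole region into cells on which the ratios
$|L_i(\ux)|/|F(\ux)|^{1/d}$ are nearly constant, and compare points with volume
in \emph{every} cell. The error in a cell is $\ll(m^{1/d}/\lambda)^{n-1}$, where
$\lambda$ is the first minimum of a norm that does not depend on $m$. So it is
enough to show that $\sum\lambda^{-1}\ll1$. This comes from a short induction on
$n$ (Proposition~\ref{cubes}). There is no truncation parameter to optimize, no
tail volume to estimate, and no count of the solutions in exceptional subspaces.

Several ingredients are borrowed. Lemmas \ref{height} and \ref{product} and
Proposition~\ref{large} are a streamlined form of Thunder's treatment of large
solutions in \cite{T1}; see also \cite{St}. Testing a form of least height
against a short lattice basis is the idea of \cite[Lemma 6]{T1}, which extends
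an argument of Schmidt. Lemma~\ref{count} is Davenport's principle \cite{D} in a
reduced basis. Counting cell by cell, with errors governed by first minima, goes
back to Schmidt's partition method \cite{S} and to work of Skriganov \cite{Sk}
and Widmer \cite{W1,W2}. What we add is Proposition~\ref{cubes} and its use to
sum over all the cells. All lemmas are proved below, and no result of
\cite{T1,T2,T3} is assumed.

Throughout, constants implied by $\ll$ and $\gg$ depend on $n$ and $d$ alone.

\section{Preparatory Lemmas}

Points are columns and coefficient vectors are rows. For a set $I$ of $n$
indices put
\[
\Delta_I=\frac{|\det(\uL_i)_{i\in I}|}{\prod_{i\in I}\|\uL_i\|}.
\]
Neither $\Delta_I$ nor $\cH(F)$ changes when the factors of $F$ are rescaled.

Let $K\subset\C$ be a number field of degree $D$. For a place $v$ of $K$, of
local degree $D_v$, let $|\cdot|_v$ extend the usual or the $p$-adic absolute
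value of $\Q$. Let $\|\cdot\|_v$ be the associated Euclidean norm if $v$ is
infinite, and the maximum norm if $v$ is finite. The absolute height of a nonzero
$\uL\in K^n$ is $H(\uL)=\prod_v\|\uL\|_v^{D_v/D}$. It is at least $1$ by the
product formula. Our one deep tool is the following.

\begin{subspace}[{Evertse \cite[Corollary]{E}}]
Let $L_1,\dots,L_n$ be linearly independent linear forms in $n\ge2$ variables
over $K$, and let $0<\delta<1$. The primitive $\ux\in\Z^n$ with
$\|\ux\|\ge\max_iH(\uL_i)$ and
\[
|L_1(\ux)\cdots L_n(\ux)|<|\det(\uL_1,\dots,\uL_n)|\,\|\ux\|^{-\delta}
\]
lie in at most $2^{60n^2}\delta^{-7n}\log4D\,\log\log4D$ proper subspaces of
$\Q^n$.
\end{subspace}

\begin{lemma}\label{height}
A decomposable form $F\in\Z[\uX]$ has a factorization over a number field of
degree at most $d!$. For this factorization $1\le H(\uL_i)\le\cH(F)$ for all
$i$, and every nonzero $\Delta_I$ is at least $\cH(F)^{-d!}$.
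\end{lemma}

\begin{proof}
Scale each factor so that its first nonzero coefficient is $1$. The automorphisms
of $\C$ permute the resulting forms, so their coefficients generate a Galois
number field $K$ of degree $D\le d!$. The form $F$ is a rational multiple of
their product, and we absorb this multiple into $L_1$.

If $v$ is finite, then $\prod_i\|\uL_i\|_v\le1$ by Gauss's lemma. If $v$ is
infinite, then $\prod_i\|\uL_i\|_v=\cH(F)$, since a conjugate of a factorization
of $F$ is again one. Hence $\prod_iH(\uL_i)\le\cH(F)$, which gives the bound on
the heights.

Suppose $\Delta_I\ne0$, and let $\Delta_{I,v}$ be its analogue at $v$. Hadamard's
inequality and the ultrametric inequality give $\Delta_{I,v}\le1$ for all $v$.
So by the product formula
\[
\Delta_I\ge\prod_v\Delta_{I,v}^{D_v}=\prod_{i\in I}H(\uL_i)^{-D}\ge\cH(F)^{-d!}.
\qedhere
\]
\end{proof}

\begin{lemma}\label{product}
Let $F\in\R[\uX]$ be decomposable with $V(F)$ finite, and put
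$\kappa=(n+1/d)/d$. Then $\uL_1,\dots,\uL_d$ have rank $n$. For each
$\ux\in\R^n$ with $F(\ux)\ne0$ there is an $I$ with $\Delta_I\neq0$ and
\[
\prod_{i\in I}\frac{|L_i(\ux)|}{\|\uL_i\|}\ll
\Bigl(\frac{|F(\ux)|}{\cH(F)}\Bigr)^{\kappa}\bigl(\Delta_I\|\ux\|\bigr)^{-1/d}.
\]
\end{lemma}

\begin{proof}
Fix such an $\ux$ and put $u_i=|L_i(\ux)|/\|\uL_i\|>0$. For $t>0$ let $s=s(t)$ be
the number, and $j=j(t)$ the rank, of the factors with $u_i\le t$. We claim that
\begin{equation}\label{rank}
\kappa s(t)\le j(t)\qquad\text{whenever } j(t)<n .
\end{equation}
We may assume $j>0$. Complex conjugation permutes the factors of $F$ up to
scalars, and preserves the $u_i$ because $\ux$ is real. So the span of our $s$
factors is defined over $\R$, and they vanish on a subspace $U\subset\R^n$ of
dimension $n-j$. Consider the set of points $\uy+\uz$ with
\[
\uy\in U,\qquad \uz\in U^\perp,\qquad \|\uy\|\ge1,\qquad
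\|\uz\|\le\|\uy\|^{1-n/j}.
\]
Its volume is a positive multiple of
$\int_{\uy\in U,\,\|\uy\|\ge1}\|\uy\|^{j-n}\,d\uy=\infty$. As $V(F)$ is finite,
$F$ must be unbounded on this set. But there
\[
|F(\uy+\uz)|\le\cH(F)\|\uz\|^s(2\|\uy\|)^{d-s}\le2^d\cH(F)\|\uy\|^{d-sn/j}.
\]
Therefore $sn\le jd-1$, and $\kappa s=(sn+s/d)/d\le j$. This proves \eqref{rank}.
Since $\kappa d>n$, taking $t$ large shows that the full set of factors has
rank $n$.

Now list the factors in order of increasing $u_i$, and let $I$ index those not
in the span of their predecessors. Then $|I|=n$, $\Delta_I\ne0$, and $j(t)$ is
the number of $i\in I$ with $u_i\le t$. Put $M=\max_{i\in I}u_i$. Since
\eqref{rank} applies for $t<M$,
\[
\kappa\sum_{i=1}^d\log\frac M{u_i}\le\int_0^M\kappa s(t)\,\frac{dt}t
\le\int_0^Mj(t)\,\frac{dt}t=\sum_{i\in I}\log\frac M{u_i}.
\]
That is, $\prod_{i\in I}u_i\le(u_1\cdots u_d)^\kappa M^{-1/d}$. Finally
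$u_1\cdots u_d=|F(\ux)|/\cH(F)$, and $M\gg\Delta_I\|\ux\|$ by Cramer's rule.
\end{proof}

We will twice use a standard fact \cite[Chapter I]{C}. If
$\ux_1,\dots,\ux_n\in\Z^n$ are linearly independent, then $\Z^n$ has a basis of
the form
\begin{equation}\label{basis}
\ub_j=c_{j1}\ux_1+\dots+c_{jj}\ux_j,\qquad 0\le c_{jk}\le1\qquad(1\le j\le n).
\end{equation}
(Take for $\ub_j$ an integer point of this shape with $c_{jj}>0$ least.)

\begin{lemma}\label{count}
Let $\nu$ be a norm on $\R^n$ and let $\lambda$ be its minimum on
$\Z^n\setminus\{\mathbf 0\}$. Let $E\subseteq\{\ux:0<\nu(\ux)\le R\}$ be a Borel
set which meets every line in at most $h$ intervals or points, where $h\ge1$.
Then
\[
|\#(E\cap\Z^n)-\vol E|\ll h\,(R/\lambda)^{n-1}.
\]
\end{lemma}

\begin{proof}
Let $B$ be the unit ball of $\nu$. By Minkowski's second theorem
\cite[Chapter VIII]{C}, there are independent $\ux_1,\dots,\ux_n\in\Z^n$ with
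$\nu(\ux_1)\le\dots\le\nu(\ux_n)$ and $\vol(B)\prod_j\nu(\ux_j)\le2^n$. The basis
\eqref{basis} then satisfies $\vol(B)\prod_j\nu(\ub_j)\ll1$.

Let $\ux=\sum y_j\ub_j\ne\mathbf 0$ and fix $j$. The ball $B$ contains the convex
hull of $\pm\ux/\nu(\ux)$ and the $\pm\ub_k/\nu(\ub_k)$ with $k\ne j$. Thus
\[
\frac{2^n}{n!}\cdot\frac{|y_j|\,\nu(\ub_j)}{\nu(\ux)\prod_k\nu(\ub_k)}\le\vol B,
\]
and so $|y_j|\ll\nu(\ux)/\lambda$. After this unimodular change of coordinates we
may therefore assume $E\subseteq[-\rho,\rho]^n$ with $\rho\ll R/\lambda$.

If $\rho<1$, then $E$ has no integer point and $\vol E\le2^n\rho^{n-1}$. Suppose
$\rho\ge1$. In the sum of the indicator function of $E$ over $\Z^n$, replace
summation by integration one coordinate at a time. The length of an interval
differs from the number of integers in it by at most $1$. So each of the $n$
steps changes the total by at most $h(2\rho+1)^{n-1}\ll h\rho^{n-1}$.
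\end{proof}

\section{Intermediate Results}

In this section $F\in\Z[\uX]$ is decomposable and of finite type, and $m\ge1$.
By a \emph{solution} we mean a nonzero integer solution to \eqref{ineq}.

\begin{proposition}\label{large}
Let $n\ge2$ and $Q=2m\cH(F)$. There is a $c=c(n,d)\ge2$ such that the solutions
with $\|\ux\|\ge Q^c$ lie in $\ll1$ rational hyperplanes.
\end{proposition}

\begin{proof}
By \eqref{one}, a solution is $g$ times a primitive solution, where
$1\le g\le m^{1/d}\le Q$. So it suffices to treat primitive solutions with
$\|\ux\|\ge Q^{c-1}$. Use the factorization of Lemma~\ref{height}; then
$\|\ux\|\ge H(\uL_i)$ for all $i$. By Lemmas \ref{height} and \ref{product},
there is an $I$ with
\[
\frac{\prod_{i\in I}|L_i(\ux)|}{|\det(\uL_i)_{i\in I}|}
\ll m^\kappa\Delta_I^{-1-1/d}\|\ux\|^{-1/d}
\le Q^{\kappa+2\cdot d!}\|\ux\|^{-1/d}.
\]
Since $Q\ge2$, the left side is less than $\|\ux\|^{-1/(2d)}$ once $c$ is large
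enough in terms of $n$ and $d$. Apply the Subspace Theorem with $\delta=1/(2d)$
to each of the at most $\binom dn$ sets $I$.
\end{proof}

The next statement is the heart of the proof. For nonzero $\ux\in\Z^n$ write
\[
\ell(\ux)=(\log|L_1(\ux)|,\dots,\log|L_d(\ux)|)\in\R^d .
\]
All cubes below have sides parallel to the axes.

\begin{proposition}\label{cubes}
For $n\ge1$ and any factorization of $F$, the vectors $\ell(\ux)$, where $\ux$
runs through the solutions, can be covered by $\ll1$ cubes of side $\log2m$.
\end{proposition}

\begin{proof}
Cubes of side $\ll\log 2m$ will do, since they can be subdivided. We use
induction on $n$. If $n=1$, then $\ell(x)=\ell(1)+(1,\dots,1)\log|x|$ with
$1\le|x|\le m^{1/d}$, and one cube is enough.

Let $n\ge2$. The restriction of $F$ to a rational hyperplane $W$, written in a
basis of $W\cap\Z^n$, is an integral form of finite type in $n-1$ variables. Its
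factors are the restrictions of the $L_i$. By induction, we may therefore
\emph{discard the solutions in any $\ll1$ rational hyperplanes}.

A substitution from $\GL_n(\Z)$ leaves the set to be covered unchanged, and
rescaling the factors only translates it. So we may assume that
\[
\cH(F)\le2\cH(F\circ T)\quad\text{for all }T\in\GL_n(\Z),\qquad
\|\uL_i\|=\cH(F)^{1/d}\quad\text{for all }i.
\]
Put $Q=2m\cH(F)$. By Proposition~\ref{large}, we may discard the solutions with
$\|\ux\|\ge Q^c$. For the others, the coordinates of $\ell(\ux)$ are at most
$(c+1)\log Q$, and their sum is nonnegative by \eqref{one}. Hence they are all at
most $d(c+1)\log Q$ in absolute value. Cover these vectors by $\ll1$ cubes of
side $(\log Q)/(2d)$.

If the solutions belonging to each cube lie in a rational hyperplane, we discard
them all and are done. Otherwise one cube contains
$\ell(\ux_1),\dots,\ell(\ux_n)$ for linearly independent solutions
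$\ux_1,\dots,\ux_n$. Let $T\in\GL_n(\Z)$ have the basis \eqref{basis} as its
columns. Then $|L_i(\ub_j)|\le nQ^{1/(2d)}|L_i(\ux_1)|$ for all $i$ and $j$, so
\[
\frac Q{4m}=\frac{\cH(F)}2\le\cH(F\circ T)\ll Q^{1/2}|F(\ux_1)|\le Q^{1/2}m .
\]
Thus $Q\ll m^4$, and our cubes already have side $\ll\log2m$.
\end{proof}

\section{Proof of Theorem 1}

For $\uk=(k_1,\dots,k_d)\in\Z^d$, let $E_\uk$ be the set of $\ux\in\R^n$ with
\[
0<|F(\ux)|\le m,\qquad
e^{k_i}\le\frac{|L_i(\ux)|}{|F(\ux)|^{1/d}}<e^{k_i+1}\quad(1\le i\le d).
\]
These cells partition the region $0<|F|\le m$. That region has volume
$m^{n/d}V(F)$ and contains every integer solution to \eqref{ineq} except
$\mathbf0$. The $d$ ratios above have product $1$, so $E_\uk$ is empty unless
$\sum k_i\le0$. From now on we consider only such $\uk$.

The factors of $F$ have rank $n$, so
\[
\nu_\uk(\ux)=\max_ie^{-k_i}|L_i(\ux)|
\]
is a norm on $\R^n$. Let $\lambda_\uk$ be its minimum on
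$\Z^n\setminus\{\mathbf0\}$. On $E_\uk$ we have $0<\nu_\uk\le em^{1/d}$.
Moreover $E_\uk$ is defined by the $2d+2$ real polynomial inequalities
\[
0<F^2\le m^2,\qquad e^{2dk_i}F^2\le|L_i|^{2d}<e^{2d(k_i+1)}F^2,
\]
each of degree at most $2d$. It therefore meets every line in $\ll1$ intervals or
points. Lemma~\ref{count} gives
\begin{equation}\label{cell}
|\#(E_\uk\cap\Z^n)-\vol E_\uk|\ll m^{(n-1)/d}\lambda_\uk^{1-n}.
\end{equation}

To sum over $\uk$, choose a nonzero $\ux\in\Z^n$ with
$\nu_\uk(\ux)=\lambda_\uk$. Each coordinate of $\ell(\ux)-\uk$ is at most
$\log\lambda_\uk$, and the sum of the coordinates is at least
$\log|F(\ux)|\ge0$. It follows that
\[
\lambda_\uk\ge1,\qquad |F(\ux)|\le\lambda_\uk^d,\qquad
\|\ell(\ux)-\uk\|_\infty\le d\log\lambda_\uk .
\]
Let $r$ be a positive integer, and apply Proposition~\ref{cubes} with $e^{dr}$ in
place of $m$. Every $\uk$ with $\lambda_\uk\le e^r$ is then within sup-distance
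$dr$ of one of $\ll1$ cubes of side $\log2+dr$. So there are $\ll r^d$ such
$\uk$. Grouping the $\uk$ according to $e^{r-1}\le\lambda_\uk<e^r$, we get
\[
\sum_\uk\lambda_\uk^{1-n}\le\sum_\uk\lambda_\uk^{-1}
\ll\sum_{r\ge1}r^de^{1-r}\ll1 .
\]
Summing \eqref{cell} now shows that $N_F(m)$ is finite and that
\[
|N_F(m)-1-m^{n/d}V(F)|\ll m^{(n-1)/d}.
\]
Since $m\ge1$, Theorem~\ref{main} follows. \qed

\section{Proof of Theorem 2}

If $0<\fm(F)\le m^{1/n}$ and $0\le a<d$, then
\[
\Bigl(\frac m{\fm(F)^{na/d}}\Bigr)^{\frac{n-1}{d-a}}
\ge\bigl(m^{1-a/d}\bigr)^{\frac{n-1}{d-a}}=m^{(n-1)/d}.
\]
Taking $a=a'(F)$ and $a=\frac dn-\frac1{n(n-1)}$, we obtain both estimates of
Theorem~\ref{thunder} from Theorem~\ref{main}, even without the logarithms.

What remains is to check that $\fm(F)>0$ and to verify the assertions about
$a'(F)$ itself. These play no part in the counting.

We first recall the definition from \cite{T3}. Note that $d\ge n$ by
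Lemma~\ref{product}. For $1\le j<n$ put
\[
c_1=\frac{(d/n)^n}{\binom dn}\le1,\qquad
q_j=\Bigl\lfloor\frac{jd}n\Bigr\rfloor+1,\qquad
\eta_j=\frac{nq_j}d-j>0,\qquad \theta_j=c_1^{(n-j)/\eta_j}.
\]
Call $T\in\GL_n(\R)$ \emph{minimizing} if $|\det T|=1$ and
$\cH(F\circ T)=\fm(F)$. For such a $T$ let $\uK_i=\uL_iT/\|\uL_iT\|$. Let
$s_j(T)$ be the largest size of a set $S\subseteq\{1,\dots,d\}$ such that
\[
\|\uK_{i_1}\wedge\dots\wedge\uK_{i_{j+1}}\|<\theta_j
\qquad\text{for all }i_1,\dots,i_{j+1}\in S.
\]
Then $a'(F)$ is the maximum of $s_j(T)/j$ over $1\le j<n$ and all
minimizing~$T$.

The next lemma replaces \cite[Lemmas 2--4]{T3} and keeps the idea, used there, of
weighting the factors in $S$. The identity \eqref{frame} and the determinant
inequality drawn from it are familiar from work on the Brascamp--Lieb inequality;
compare \cite{B}.

\begin{lemma}\label{aprime}
Let $F\in\R[\uX]$ be decomposable with $V(F)$ finite. Then a minimizing $T$
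exists, so $\fm(F)>0$. Every minimizing $T$ satisfies $s_j(T)\le jd/n$ for
$1\le j<n$.
\end{lemma}

\begin{proof}
Let $B$ be the Euclidean unit ball. Choose $R$ so that the part of
$\{|F|\le\cH(F)\}$ outside $RB$ has volume less than $\frac12\vol B$. If
$|\det T|=1$ and $\cH(F\circ T)\le\cH(F)$, then $|F|\le\cH(F)$ on the ellipsoid
$TB$. So at least half of its volume lies in $RB$, and its shortest semi-axis
$\sigma$ satisfies $2\sigma(2R)^{n-1}\ge\frac12\vol B$. The semi-axes have
product $1$, so these $T$ form a compact set. Hence a minimizing $T$ exists.

Fix one. The Hermitian matrix $P=\sum_i\uK_i^*\uK_i$ has trace $d$. It is real,
because conjugation permutes its summands. For every real symmetric $X$ of
trace~$0$, minimality gives
\[
0=\frac{d}{d\tau}\log\cH\bigl(F\circ(Te^{\tau X})\bigr)\Big|_{\tau=0}=\tr(PX).
\]
So $P$ is scalar, that is,
\begin{equation}\label{frame}
\frac nd\sum_{i=1}^d\uK_i^*\uK_i=\mathrm{Id}.
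\end{equation}

Suppose $s_j(T)\ge q_j$. Then there are a set $S$ of size $q_j$ and a number $w$
with $0<w<\theta_j$ such that all $(j+1)$-fold wedge products from $S$ have norm
at most $w$. Put
\[
t=w^{-1/(n-j)}>1,\qquad A=\frac nd\sum_{i\in S}\uK_i^*\uK_i .
\]
By \eqref{frame}, the eigenvalues $\alpha$ of $A$ lie in $[0,1]$, so
$t^\alpha\le1+(t-1)\alpha$ by convexity. Their sum is $j+\eta_j$. Using
\eqref{frame} again and the Cauchy--Binet formula,
\[
t^{j+\eta_j}\le\det\bigl(\mathrm{Id}+(t-1)A\bigr)
=\Bigl(\frac nd\Bigr)^n\sum_{|I|=n}t^{|I\cap S|}\,|\det(\uK_i)_{i\in I}|^2 .
\]
A summand is at most $t^j$ if $|I\cap S|\le j$, and at most $t^nw^2\le t^j$
otherwise. Hence $t^{\eta_j}\le1/c_1$. This says $w\ge\theta_j$, a
contradiction.
\end{proof}

Any one-element set $S$ qualifies in the definition of $s_1(T)$, so
$a'(F)\ge1$. By Lemma~\ref{aprime}, $a'(F)=s/j$ for integers $s$ and $j$ with
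$1\le j<n$ and $sn\le jd$. If $\gcd(n,d)=1$, then $n\nmid jd$, and so
$a'(F)<d/n$. Whenever $a'(F)<d/n$ we have $sn\le jd-1$, whence
\[
a'(F)\le\frac dn-\frac1{nj}\le\frac dn-\frac1{n(n-1)}.
\]
This completes the proof of Theorem~\ref{thunder}. \qed

\section{An Example}

Fix a form $F$ as in Theorem~\ref{main}. For a positive integer $q$ let
\[
F_q(\uX)=F(X_1,\dots,X_{n-1},qX_n).
\]
This is an integral form of finite type, and $V(F_q)=V(F)/q$. Every integer point
with $x_n=0$ and $\|\ux\|\le(m/\cH(F))^{1/d}$ satisfies $|F_q(\ux)|\le m$.
Letting $q\to\infty$ with $m$ fixed, we find that
\[
\sup_q\,\bigl|N_{F_q}(m)-m^{n/d}V(F_q)\bigr|\gg\bigl(m/\cH(F)\bigr)^{(n-1)/d}.
\]
So among error terms that do not depend on the form, the one in
Theorem~\ref{main} has the best possible order of magnitude.

\end{document}
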